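\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lk}{\mathscr{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathit{fm}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Clo}{\operatorname{Clo}}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\PP}{\textup{\textsf{P}}}
\newcommand{\NP}{\textup{\textsf{NP}}}
\newcommand{\TN}{\textup{\textsf{2NEXPTIME}}}
\newcommand{\Cinf}{\mathrm{C}^{\omega}_{\infty\omega}}

\begin{document}

\title{A Complexity Dichotomy for Guarded Monotone Strict NP}
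\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every problem definable in Guarded Monotone Strict NP (GMSNP) is in \PP{} or \NP-complete. This answers a question of Bienvenu, ten Cate, Lutz, and Wolter.

Barsukov, Pinsker, and Rydval showed that containment and FO-rewritability for GMSNP are \TN-complete. We obtain the same tight bound for Datalog-rewritability and, assuming $\PP\neq\NP$, for polynomial-time solvability. We also show that a GMSNP sentence is Datalog-rewritable as soon as it is expressible in finite-variable infinitary logic with counting.

All these results come from one transfer theorem. A connected GMSNP sentence has a natural reduction to a finite-domain constraint satisfaction problem, and we prove that the algebraic obstructions to tractability and to bounded width of that problem lift to the $\omega$-categorical template of the sentence.
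\end{abstract}

\maketitle

\section{Introduction}

Can the edges of a given graph be coloured red and blue without creating a monochromatic triangle? \emph{Guarded Monotone Strict NP} (GMSNP) is the logic of such questions. One colours the tuples of the input structure, and none of finitely many coloured patterns may map homomorphically to the result. In this article, we classify the complexity of all problems of this kind.

\subsection{A brief history of the dichotomy question}

Feder and Vardi~\cite{FV} introduced MMSNP, the analogous logic for colourings of vertices. They showed that its problems are equivalent to finite-domain \emph{Constraint Satisfaction Problems} (CSPs) under randomised reductions, which Kun~\cite{Kun} derandomised. By the theorem of Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk}, MMSNP therefore has a \PP/\NP-complete dichotomy. A second proof, through $\omega$-categorical structures, is due to Bodirsky, Madelaine, and Mottet~\cite{BMM}.

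Colourings of tuples were studied by Madelaine~\cite{Mad} and by Bienvenu, ten Cate, Lutz, and Wolter~\cite{BCLW}. The latter authors defined GMSNP, related it to ontology-mediated queries, and asked whether it has a dichotomy. Positive answers were found for orientation problems with forbidden tournaments~\cite{BG,BiM} and for some edge-colouring problems~\cite{BMP}. Most recently, Barsukov, Feller, Hadek, and Perinti~\cite{BFHP} settled the case of edge-colourings of graphs in which all forbidden patterns are cliques.

\subsection{The logic GMSNP}

Let $\tau$ be a finite relational signature. A GMSNP sentence has the form $\Phi=\exists X_1,\dots,X_n\,\forall\bar x\,\phi$, where $\phi$ is a conjunction of clauses over $\tau\cup\sigma$ and $\sigma=\{X_1,\dots,X_n\}$. Two conditions are imposed on every clause:
\begin{itemize}
\item each positive literal is a $\sigma$-atom (\emph{monotonicity});
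\item the variables of each positive literal occur together in some negated $(\tau\cup\sigma)$-atom of the clause (\emph{guardedness}).
\end{itemize}
We write $\fm(\Phi)$ for the class of finite models of $\Phi$. The sentence is \emph{FO-rewritable} if $\fm(\Phi)$ is first-order definable, and \emph{Datalog-rewritable} if the complement of $\fm(\Phi)$ is definable in Datalog. The \emph{containment problem} asks whether $\fm(\Phi_1)\subseteq\fm(\Phi_2)$.

The main theorem of Barsukov, Pinsker, and Rydval~\cite{BPR} places containment and FO-rewritability for GMSNP in \TN, matching the lower bounds of Bourhis and Lutz~\cite{BL}. Datalog-rewritability is \TN-complete for MMSNP~\cite{BL,MNPW}. For GMSNP it was, to our knowledge, not known to be decidable.

\subsection{Contributions}

\begin{theorem}\label{thm:dichotomy}
For every GMSNP sentence $\Phi$, the class $\fm(\Phi)$ is in \PP{} or \NP-complete.
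\end{theorem}

By the correspondence in~\cite{BCLW}, it follows that every Boolean union of conjunctive queries mediated by a guarded first-order ontology has data complexity in \PP{} or is \textsf{coNP}-complete.

Our second result extends the main theorem of~\cite{BPR} to the remaining questions about rewritability and evaluation. We write $\Cinf$ for finite-variable infinitary logic with counting. It contains Datalog and fixed-point logic with counting.

\begin{theorem}\label{thm:meta}\leavevmode
\begin{enumerate}
\item Datalog-rewritability for GMSNP is \TN-complete.
\item If $\PP\neq\NP$, then deciding whether $\fm(\Phi)\in\PP$ for a given GMSNP sentence $\Phi$ is \TN-complete.
\item A GMSNP sentence $\Phi$ is Datalog-rewritable if and only if $\fm(\Phi)$ is definable in $\Cinf$.
\end{enumerate}
\end{theorem}

Both theorems follow from an algebraic classification of connected sentences. The terminology is explained in Section~\ref{sec:prelim}.

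\begin{theorem}\label{thm:connected}
Let $\Phi$ be a connected GMSNP sentence. There are a first-order reduct $\fr A_\Phi$ of a finitely bounded homogeneous structure with $\CSP(\fr A_\Phi)=\fm(\Phi)$, and a finite structure $\fr T_\Phi$ computable from $\Phi$ in 2-exponential time, such that the following hold.
\begin{enumerate}
\item If $\fr T_\Phi$ has a Siggers polymorphism, then $\fm(\Phi)\in\PP$. Otherwise $\fr A_\Phi$ pp-constructs every finite structure, and $\fm(\Phi)$ is \NP-complete.
\item If $\fr T_\Phi$ has 3-4 weak near-unanimity polymorphisms, then $\Phi$ is Datalog-rewritable. Otherwise $\fr A_\Phi$ pp-constructs linear equations over a finite prime field, and $\fm(\Phi)$ is not definable in $\Cinf$.
\end{enumerate}
\end{theorem}

In particular, the Bodirsky--Pinsker dichotomy conjecture holds for all CSPs expressible in GMSNP.

\subsection{Outline}

Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:templates} defines $\fr A_\Phi$ and $\fr T_\Phi$ and reduces $\fm(\Phi)$ to $\CSP(\fr T_\Phi)$. The difficulty is to transfer hardness in the opposite direction.

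A polymorphism of $\fr A_\Phi$ induces different polymorphisms of $\fr T_\Phi$ in different regions of its domain. We therefore need a witness of hardness that does not depend on the region. An example shows that this is too much to ask for. The problem ``is the neighbourhood of every vertex 3-colourable?'' is expressed in GMSNP by colouring arcs. Two solutions can be mixed at will, with each vertex using either one on its outgoing arcs. The hardness becomes visible only when a vertex is held fixed.

In Section~\ref{sec:links}, we prove that holding a bounded set $F$ of vertices fixed always suffices. The witness is then found in the \emph{link} of $F$, where only the tuples containing all of $F$ may be recoloured. Polymorphisms of $\fr A_\Phi$ do recolour other tuples. In Section~\ref{sec:transfer}, we undo these changes by local symmetries, called \emph{gauges}, and show that the choice of gauge does not matter. Section~\ref{sec:proofs} derives the three theorems.

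\subsection{Related work}

The closest work is~\cite{BFHP}. That paper introduced \emph{cut-homotopies}, which pass from one polymorphism to another across a cut of the input graph. It used Ramsey theory to show that a witness of hardness invariant under cut-homotopies gives a hardness reduction. Proposition~\ref{prop:link} and Lemma~\ref{lem:unique} are versions of this idea relative to $F$. Links and gauge fixing are what allow us to treat arbitrary arities and patterns, and the same argument also covers bounded width.

The infinite template is a variant of those in~\cite{BD,BKS,BPR}, and it records pieces of patterns as in~\cite{HN}. The reduction to a finite structure of types is due to Bodirsky and Mottet~\cite{BM}. Canonical behaviours obtained from Ramsey theory go back to~\cite{BPT}. Of the main theorem of~\cite{BPR}, we use only the part on containment, and only for Theorem~\ref{thm:meta}.

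\section{Preliminaries}\label{sec:prelim}

\subsection{Structures and logic}

Structures are relational, all arities are positive, and input structures are non-empty. We often use one letter for a structure and its domain. The substructure of $U$ on $z$ is written $U|_z$. A \emph{fact} of $U$ is an atom that holds in $U$. Two elements are \emph{adjacent} if they occur in a common fact, and connectedness refers to this graph. The \emph{pullback} of $U$ along a map $h\colon V\to U$ is the structure on $V$ in which an atom holds if and only if its image under $h$ holds in $U$. The class of finite structures with a homomorphism to $\fr A$ is $\CSP(\fr A)$.

Negated equalities can be removed from a GMSNP sentence by substitution, and a sentence with an empty clause is trivial. We assume that neither occurs. A sentence is \emph{connected} if, in each clause, the negated atoms form a connected structure on the variables of the clause. The class $\fm(\Phi)$ is always closed under substructures. For connected $\Phi$, it is also closed under disjoint unions.

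\begin{theorem}[\cite{BKS}, {\cite[Prop.~3.1 and Thm.~1.2]{BPR}}]\label{thm:BPR}
Every GMSNP sentence can be converted in exponential time into an equivalent disjunction of connected GMSNP sentences, each of polynomial size. Containment for GMSNP is in \TN.
\end{theorem}

We say that \emph{Duplicator wins the $k$-pebble game} on $(I,\fr A)$ if there is a non-empty family of partial homomorphisms from $I$ to $\fr A$, with domains of size at most $k$, that is closed under restrictions and in which every member with a smaller domain extends to any further element.

\begin{theorem}[\cite{BD}]\label{thm:BD}
If $\fr A$ is $\omega$-categorical, then the class of finite $I$ such that Duplicator does not win the $k$-pebble game on $(I,\fr A)$ is definable in Datalog.
\end{theorem}

\subsection{Clones}

The clone of polymorphisms of $\fr A$ is $\Pol(\fr A)$, and the clone of term operations of an algebra $D$ is $\Clo(D)$. We use the \emph{Siggers} condition and the \emph{3-4 weak near-unanimity} condition:
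\begin{align*}
\Sigma_1\colon\quad & s(x,y,z,x)=s(y,x,y,z),\\
\Sigma_2\colon\quad & s(y,x,x)=s(x,y,x)=s(x,x,y)\\
&\quad=s'(y,x,x,x)=s'(x,y,x,x)=s'(x,x,y,x)=s'(x,x,x,y).
\end{align*}
A clone \emph{satisfies} a condition if it contains operations for which the identities hold. Throughout, $\Sigma$ stands for $\Sigma_1$ or $\Sigma_2$.

\begin{theorem}\label{thm:finite}
Let $\fr T$ be a finite structure with relations of arity at most two.
\begin{enumerate}
\item If $\Pol(\fr T)$ satisfies $\Sigma_1$, then $\CSP(\fr T)\in\PP$ \textup{\cite{Bul,Zhuk}}.
\item If $\Pol(\fr T)$ satisfies $\Sigma_2$, then $I\in\CSP(\fr T)$ whenever Duplicator wins the $3$-pebble game on $(I,\fr T)$ \textup{\cite{BK,KKVW,Barto}}.
\end{enumerate}
\end{theorem}

An algebra $D$ is \emph{$\Sigma_1$-bad} if it has two elements and only projections as operations. It is \emph{$\Sigma_2$-bad} if it is $\Sigma_1$-bad, or if $D$ is a faithful simple module over a finite ring $\Lambda$ and $\Clo(D)$ consists of all maps $\sum r_ix_i$ with $r_i\in\Lambda$ and $\sum r_i=1$. In the second case $\Lambda$ is a simple ring, so its characteristic $\kappa$ is prime. In the first case we identify $D$ with $\Z_2$ and put $\Lambda=\Z_2$ and $\kappa=2$. In both cases, every term operation has a unique vector of \emph{coefficients} in $\Lambda$.

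A $\Sigma$-bad algebra does not satisfy $\Sigma$. For $\Sigma_2$, all seven coefficients would equal some $r$ with $3r=4r=1$. Moreover, a bad algebra has no proper subalgebra with more than one element. A \emph{subfactor} of an algebra is a homomorphic image of a subalgebra.

\begin{theorem}[\cite{Sig,KMM,KKVW,Val,Sze}]\label{thm:bad}
A finite idempotent algebra whose clone does not satisfy $\Sigma$ has a $\Sigma$-bad subfactor.
\end{theorem}

The following observation is standard.

\begin{lemma}\label{lem:subfactor}
Let $h\colon A\to A'$ be a homomorphism of idempotent algebras. A bad subfactor of $A$ is a subfactor of $A'$ or of some preimage $h^{-1}(a')$. In particular, a bad subfactor of a finite product of idempotent algebras is a subfactor of one of the factors.
\end{lemma}

\begin{proof}
Let $\theta$ map the subalgebra $S$ onto the bad algebra $D$. If $\theta$ is constant on every set $S\cap h^{-1}(a')$, then it factors through $h(S)$. Otherwise one of these sets is mapped onto a subalgebra with at least two elements, which is $D$.
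\end{proof}

For an $n$-ary operation $f$ and a map $\pi\colon[n]\to[m]$, put $f^\pi(x_1,\dots,x_m)=f(x_{\pi(1)},\dots,x_{\pi(n)})$. An arity-preserving map $\eta$ from $\Pol(\fr A)$ to a clone on a finite set is a \emph{minion homomorphism} if $\eta(f^\pi)=\eta(f)^\pi$ for all $f$ and $\pi$. It is \emph{uniformly continuous} if, for each $n$, there is a finite subset of $A^n$ such that the values of an $n$-ary $f$ on this set determine $\eta(f)$.

\begin{theorem}[\cite{BOP}]\label{thm:BOP}
An $\omega$-categorical structure $\fr A$ pp-constructs a finite structure $\fr E$ if and only if there is a uniformly continuous minion homomorphism $\Pol(\fr A)\to\Pol(\fr E)$. In that case, $\CSP(\fr E)$ reduces to $\CSP(\fr A)$ in polynomial time.
\end{theorem}

Let $\fr E_\kappa$ be the structure on $\Z_\kappa$ with the relations $x_1+\dots+x_j=b$ for $j\le3$ and $b\in\Z_\kappa$.

\begin{theorem}[\cite{ABD}; see also~\cite{BR}]\label{thm:ABD}
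If $\fr A$ pp-constructs $\fr E_\kappa$ for a prime $\kappa$, then $\CSP(\fr A)$ is not definable in $\Cinf$.
\end{theorem}

\subsection{Structural Ramsey theory}

A class of finite linearly ordered structures is \emph{Ramsey} if, for all members $U,V$ and every $c$, there is a member $W$ such that every $c$-colouring of the copies of $U$ in $W$ is constant on the copies inside some copy of $V$.

A structure is \emph{irreducible} if any two distinct elements are adjacent. A \emph{completion} of a structure is an irreducible structure to which it has a homomorphism that is an embedding on each irreducible substructure. The next result is the theorem of Hubi\v{c}ka and Ne\v{s}et\v{r}il on locally finite subclasses~\cite[Sec.~2.1]{HN}, applied to the class of all ordered structures, which is Ramsey by~\cite{NR}.

\begin{theorem}\label{thm:HN}
Let $\mathcal C$ be a hereditary class of finite linearly ordered structures with strong amalgamation, and let $w\in\mathbb N$. Suppose that a finite structure $U$ has a completion in $\mathcal C$ whenever
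\begin{enumerate}
\item $U$ has a linearly ordered completion,
\item all irreducible substructures of $U$ are in $\mathcal C$, and
\item every substructure of $U$ with at most $w$ elements has a completion in $\mathcal C$.
\end{enumerate}
Then $\mathcal C$ is Ramsey.
\end{theorem}

\section{Two templates}\label{sec:templates}

Until the end of Section~\ref{sec:transfer}, we fix a connected GMSNP sentence $\Phi$. Let $w$ be the maximum of its arities and of the numbers of variables in its clauses, and put $\ell=w+2$.

\subsection{Pieces and free amalgams}

Introduce a symbol $\overline X$ for each $X\in\sigma$. The \emph{pattern} of a clause is the structure $N$ on its variables whose facts are the atoms that occur negated in the clause, together with $\overline X(\bar y)$ for each positive literal $X(\bar y)$. Patterns are connected. We take the variable sets of different patterns to be disjoint.

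Let $Y$ be a non-empty connected subset of a pattern $N$. Let $\partial Y$ list, in a fixed order, the elements outside $Y$ that are adjacent to $Y$. If $Y\neq N$, introduce a symbol $P_Y$ of arity $|\partial Y|$. If $Y=N$, read $P_Y(\partial Y)$ as $\bot$. Let $\tau^+$ consist of $\tau$, $\sigma$, and all symbols $\overline X$ and $P_Y$.

For $Z\subseteq Y$, the \emph{rule} $(Y,Z)$ is the Horn clause with head $P_Y(\partial Y)$ whose body consists of
\begin{itemize}
\item the facts of $N$ that meet $Z$ and avoid $Y\setminus Z$, and
\item the atoms $P_{Y'}(\partial Y')$ for all components $Y'$ of $Y\setminus Z$.
\end{itemize}
Its variables are $Z\cup\partial Y$, and all of them occur in the body. For $Z=\emptyset$, the rule is a tautology. For $Z\ne\emptyset$, every atom of the body has a variable in $Z$, because $Y$ is connected. The rule $(N,N)$ forbids homomorphisms from $N$.

Let $\K$ be the class of finite $\tau^+$-structures that satisfy all rules, and let $\K(z)$ be the set of its members with domain $z$. The rules are Horn clauses without equality. Hence $\K$ is closed under pullbacks, and $\K(z)$ is closed under intersecting the sets of facts. A structure belongs to $\K$ if all its substructures with at most $w$ elements do.

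No fact of $N$ meets two components of $Y\setminus Z$. Therefore:
\begin{itemize}
\item[$(*)$] If $Y'$ is a component of $Y\setminus Z$ and $Z'\subseteq Y'$, then replacing $P_{Y'}(\partial Y')$ in the body of $(Y,Z)$ by the body of $(Y',Z')$ gives the body of $(Y,Z\cup Z')$.
\end{itemize}
Let $\cl(U)$ be the closure of a structure $U$ under the rules with a head other than $\bot$. By $(*)$, each new fact of $\cl(U)$ is obtained by one rule application to facts of $U$, and so involves at most $w$ elements. Also by $(*)$, we have $\cl(U)\in\K$ unless the body of a rule with head $\bot$ is satisfied in $U$.

\begin{lemma}\label{lem:amalgam}
Let $U_1,U_2\in\K$ induce the same structure on $U_1\cap U_2$. Then the \emph{free amalgam} $U_1\otimes U_2:=\cl(U_1\cup U_2)$ belongs to $\K$ and has $U_1$ and $U_2$ as substructures. If $V_i$ is a substructure of $U_i$ containing $U_1\cap U_2$ for $i=1,2$, then $V_1\otimes V_2$ is a substructure of $U_1\otimes U_2$.
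\end{lemma}

\begin{proof}
Suppose that $h$ satisfies the body of $(Y,Z)$ in $U_1\cup U_2$ and that $h(\partial Y)\subseteq U_1$. By symmetry, the first statement follows if we show that the head holds in $U_1$; for the head $\bot$, this means that no such $h$ exists. Put $Z_1=\{y\in Z: h(y)\in U_1\}$. It suffices to check that $h$ satisfies the body of $(Y,Z_1)$ in $U_1$.

Every fact of $U_1\cup U_2$ with all entries in $U_1$ is a fact of $U_1$. This deals with the facts of $N$ in that body, and with the components of $Y\setminus Z_1$ that are disjoint from $Z$. Let $Y'$ be a component with $Z'=Y'\cap Z\neq\emptyset$. By $(*)$, $h$ satisfies the body of $(Y',Z')$ in $U_1\cup U_2$. Each of its atoms has a variable in $Z'$, and $h(Z')\subseteq U_2\setminus U_1$. So the whole body holds in $U_2$, and hence so does $P_{Y'}(h(\partial Y'))$. This is absurd if $Y'=N$. Otherwise the entries of this fact lie in $h(Z_1\cup\partial Y)\subseteq U_1$, so it holds in $U_1$.

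For the second statement, note that $U_1\otimes V_2=U_1\otimes(V_1\otimes V_2)$ and $U_1\otimes U_2=(U_1\otimes V_2)\otimes U_2$, and apply the first statement twice.
\end{proof}

Suppose that $E\subseteq W$ and that $W\setminus E$ is partitioned into \emph{layers} $L_0,\dots,L_\ell$. A fact is \emph{short} if its entries lie in $E\cup L_j\cup L_{j+1}$ for some $j$.

\begin{lemma}\label{lem:layers}
If $W\in\K$ is the closure of its short facts, then
$W|_{E\cup L_0\cup L_\ell}=W|_{E\cup L_0}\otimes W|_{E\cup L_\ell}$.
\end{lemma}

\begin{proof}
The facts on the right clearly hold on the left. A fact on the left is short or is derived from short facts on at most $w$ elements. These elements avoid some layer $L_j$ with $0<j<\ell$. So the fact holds in the free amalgam of the substructures on $E\cup\bigcup_{i<j}L_i$ and on $E\cup\bigcup_{i>j}L_i$. Now use the second statement of Lemma~\ref{lem:amalgam}.
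\end{proof}

\subsection{The templates}

By Lemma~\ref{lem:amalgam}, $\K$ has a Fra\"iss\'e limit $\fr C$. It is homogeneous and finitely bounded. Following~\cite{BPR}, we only regard a $\tau$-fact as present when its subtuples have been coloured. For $R\in\tau$, let
\[
R^*(\bar x)\ :=\ R(\bar x)\wedge\bigwedge_{X\in\sigma}\ \bigwedge_{\bar y}\bigl(X(\bar y)\vee\overline X(\bar y)\bigr),
\]
where $\bar y$ ranges over the tuples of variables from $\bar x$ of the right length. Let $\fr A_\Phi$ be the $\tau$-structure on the domain of $\fr C$ in which each $R$ is interpreted by $R^*$.

\begin{lemma}\label{lem:template}
For a finite $\tau$-structure $I$, the following are equivalent:
\begin{enumerate}
\item $I\models\Phi$;
\item some $U\in\K(I)$ satisfies $R^*(\bar u)$ for every fact $R(\bar u)$ of $I$;
\item $I\in\CSP(\fr A_\Phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (2) and (3) are equivalent because $U$ embeds into $\fr C$ and $\K$ is closed under pullbacks. Given (1), expand $I$ by witnessing relations $X$ and their complements $\overline X$. No pattern maps to this expansion, so its closure is as in (2).

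Given (2), interpret each $X\in\sigma$ by those tuples in $X^U$ whose entries lie in a common fact of $I$. Suppose that an assignment $h$ violates a clause. The atoms that occur negated in the clause then hold in $U$, and each of them lies within a fact of $I$. By guardedness, so does $h(\bar y)$ for each positive literal $X(\bar y)$. As this literal is false, $X(h(\bar y))$ fails in $U$, and the definition of $R^*$ gives $\overline X(h(\bar y))$. Thus $h$ maps the pattern of the clause to $U$, a contradiction.
\end{proof}

The structure $\fr T_\Phi$ has domain $\bigcup_{k=0}^w\K([k])$ and the following relations:
\begin{itemize}
\item each set $\K([k])$, called a \emph{sort};
\item for $q\subseteq[k]$, the graph of the map $\K([k])\to\K([|q|])$ that restricts to $q$ and renumbers increasingly;
\item for $R\in\tau$ and a tuple $\bar u$ over $[k]$, the set of members of $\K([k])$ that satisfy $R^*(\bar u)$.
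\end{itemize}
Since $|\tau^+|$ is at most exponential in $|\Phi|$ and $|\K([k])|\le 2^{|\tau^+|w^w}$, we can compute $\fr T_\Phi$ in 2-exponential time.

\begin{proposition}\label{prop:upper}
If $\Pol(\fr T_\Phi)$ satisfies $\Sigma_1$, then $\fm(\Phi)\in\PP$. If it satisfies $\Sigma_2$, then $\Phi$ is Datalog-rewritable.
\end{proposition}

\begin{proof}
Given $I$, order it arbitrarily and build an instance $J$ of $\CSP(\fr T_\Phi)$ as follows. Each $z\subseteq I$ with $|z|\le w$ is a variable of sort $\K([|z|])$, which we identify with $\K(z)$. The constraints say that the values are compatible under restriction and that $R^*(\bar u)$ holds for each fact $R(\bar u)$ of $I$ within $z$. Solutions of $J$ correspond to the structures in Lemma~\ref{lem:template}(2). So the first claim follows from Theorem~\ref{thm:finite}(1).

Suppose that Duplicator wins the $3w$-pebble game on $(I,\fr A_\Phi)$. Take at most three variables of $J$ and a member $h$ of her family defined on their union, and assign to each variable $z$ the pullback of $\fr C$ along $h|_z$. These assignments show that she wins the $3$-pebble game on $(J,\fr T_\Phi)$. Under $\Sigma_2$, Theorem~\ref{thm:finite}(2) gives $I\models\Phi$. Conversely, she wins on every model of $\Phi$. The second claim now follows from Theorem~\ref{thm:BD}.
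\end{proof}

The next two sections prove the converse, which is our main technical result.

\begin{theorem}[Transfer]\label{thm:transfer}
If $\Pol(\fr T_\Phi)$ does not satisfy $\Sigma$, then there are a $\Sigma$-bad algebra $D$ and a uniformly continuous minion homomorphism $\Pol(\fr A_\Phi)\to\Clo(D)$.
\end{theorem}

\section{Links}\label{sec:links}

Let $\fr B$ be a core of $\fr T_\Phi$ and let $\rho\colon\fr T_\Phi\to\fr B$ be a retraction. Then $\fr B$ is closed under the restriction maps, and all its endomorphisms are bijective.

A \emph{face} is a subset of $\Q$ with at most $w$ elements. We always transport structures and operations between faces of equal size along the increasing bijection. For a face $p$, let $B(p)\subseteq\K(p)$ be the set corresponding to $B\cap\K([|p|])$.

\subsection{Gauges and link clones}

A \emph{gauge} is a family $\gamma$ of maps $\gamma_p\colon B(p)\to B(p)$, one for each face $p$, that commute with restrictions and preserve the truth of every $R^*(\bar u)$. It is \emph{supported on} a set $E$ if $\gamma_p=\id$ whenever $E\not\subseteq p$.

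\begin{lemma}\label{lem:rigid}
All maps in a gauge are bijective, and the gauges form a group.
\end{lemma}

\begin{proof}
Suppose that $\gamma_p$ is not injective, and let $V\subseteq\Q$ be a large finite set. Translates of $\gamma$ by automorphisms of $(\Q;<)$ are gauges. Composing one suitable translate for each $|p|$-subset of $V$ gives a gauge $\gamma'$ that is non-injective at all these subsets. By Ramsey's theorem, $V$ has a $w$-subset on whose subsets $q$ the map $\gamma'_q$ depends only on $|q|$. This yields a non-injective endomorphism of $\fr B$, a contradiction. Finally, a permutation of a finite set that preserves a subset also preserves its complement, so the inverse of a gauge is a gauge.
\end{proof}

Let $F$ be a face and $a\in B(F)$. A \emph{fibre} at a face $p\supseteq F$ is a maximal non-empty set of structures in $B(p)$ that restrict to $a$ on $F$ and agree with one another on every subset of $p$ that does not contain $F$. An $n$-ary member $g$ of the \emph{link clone} $\Lk(a)$ consists of an idempotent $n$-ary operation on each fibre at each face $p\supseteq F$. These operations, all denoted $g_p$, must satisfy:
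\begin{itemize}
\item[(L1)] $g_p(x_1,\dots,x_n)|_q=g_q(x_1|_q,\dots,x_n|_q)$ whenever $F\subseteq q\subseteq p$;
\item[(L2)] if $R^*(\bar u)$ holds in all of $x_1,\dots,x_n$, then it holds in $g_p(x_1,\dots,x_n)$.
\end{itemize}
Composition is performed fibre by fibre. Thus each fibre is a finite idempotent algebra with operations indexed by $\Lk(a)$, and restrictions are homomorphisms. For $F=\emptyset$, the only fibre at $p$ is $B(p)$, and we write $\Lk(\emptyset)$.

\begin{lemma}\label{lem:start}
If $\Lk(\emptyset)$ satisfies $\Sigma$, then so does $\Pol(\fr T_\Phi)$.
\end{lemma}

\begin{proof}
By Ramsey's theorem, there is a $w$-element face on whose subsets $q$ the witnessing operations depend only on $|q|$. This gives operations on the sorts of $\fr B$. Compose them with $\rho$, and give them one fixed value on all tuples that meet several sorts. The results are polymorphisms of $\fr T_\Phi$. They satisfy $\Sigma$, since both sides of each identity contain the same variables.
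\end{proof}

\subsection{An invariant witness}

For $g\in\Lk(a)$ and an increasing injection $\iota\colon\Q\to\Q$ that fixes $F$ pointwise, define $g^\iota\in\Lk(a)$ by $g^\iota_q=g_{\iota(q)}$. A \emph{clone homomorphism} is a map that preserves arities, projections, and composition.

\begin{proposition}\label{prop:link}
Suppose that $\Lk(\emptyset)$ does not satisfy $\Sigma$. Then there are a face $F$, a structure $a\in B(F)$, a $\Sigma$-bad algebra $D$, and a clone homomorphism $\xi\colon\Lk(a)\to\Clo(D)$ such that $\xi(g^\iota)=\xi(g)$ for all $g$ and $\iota$.
\end{proposition}

\begin{proof}
Choose $F$ and $a$ such that $\Lk(a)$ does not satisfy $\Sigma$ and $|F|$ is as large as possible.

\smallskip\emph{Step 1: The subfactor.}
By compactness, $\Sigma$ already fails in a product of finitely many fibres. By Theorem~\ref{thm:bad} and Lemma~\ref{lem:subfactor}, some fibre has a $\Sigma$-bad subfactor $D$. Let $p$ be an inclusion-minimal face at which a fibre has $D$ as a subfactor. Apply Lemma~\ref{lem:subfactor} to the product of the restrictions to all $q$ with $F\subseteq q\subsetneq p$. We obtain a subalgebra $S$ of that fibre, whose members agree on all proper subsets of $p$, and a surjective homomorphism $\theta\colon S\to D$. Let $\xi(g)$ be the operation that $g_p$ induces on $D$. Then $\xi$ is a clone homomorphism onto $\Clo(D)$.

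The value $\xi(g^\iota)$ depends only on $\iota|_p$. Any two increasing injections $p\to\Q$ fixing $F$ are connected by moving one point at a time: move from each of them to their pointwise maximum, from right to left. Two such injections that differ at just one point $v$ have extensions to $\Q$ that differ only at $v$.

So suppose that the proposition fails for $\xi$. Then there are $v\in p\setminus F$ and $H,H'\in\Lk(a)$ with $\xi(H)\neq\xi(H')$ that coincide at all faces not containing $v$. We call operations that coincide at these faces \emph{compatible}. Compatibility is an equivalence relation preserved by composition. Put $F'=F\cup\{v\}$.

\smallskip\emph{Step 2: We have $p\neq F'$.}
Suppose that $p=F'$. Choose a tuple $\bar b$ over $S$ with $\theta(H_p(\bar b))\neq\theta(H'_p(\bar b))$. Define
\[
H''_q(\bar x)=\begin{cases}H'_q(\bar x)&\text{if $p\subseteq q$ and $\bar x|_p=\bar b$,}\\ H_q(\bar x)&\text{otherwise.}\end{cases}
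\]
Compatibility gives (L1), so $H''\in\Lk(a)$. The maps $\theta\circ H_p$ and $\theta\circ H''_p$ differ at exactly one tuple over $S$. But the difference of two idempotent linear maps on $D$ is invariant under adding constant tuples. So $\xi(H)$ and $\xi(H'')$ differ at no tuple or at several tuples, a contradiction.

Consequently, all members of $S$ restrict to the same $a'\in B(F')$, and $S$ lies in a single fibre of $\Lk(a')$. By the choice of $F$, the clone $\Lk(a')$ satisfies $\Sigma$. Fix operations that witness this. We will use them to satisfy $\Sigma$ in $\Clo(D)$.

\smallskip\emph{Step 3: Compatible operations inducing all projections.}
Let $\Gamma$ be the set of pairs $(r,r')$, where $r$ and $r'$ are the first coefficients of $\xi(G)$ and $\xi(G')$ for compatible binary $G,G'$. Identifying variables in $H$ and $H'$ gives a pair with $r\neq r'$. If $D$ has only projections, it follows by symmetry that $(1,0)\in\Gamma$. Otherwise $\Gamma$ contains the diagonal of $\Lambda^2$ and is closed under $x-y+z$. It is also closed under multiplication, by the composition $G_1(G_2(x,y),y)$. Hence $\{r:(r,0)\in\Gamma\}$ is a non-zero two-sided ideal of the simple ring $\Lambda$, and again $(1,0)\in\Gamma$.

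Let $G,G'$ witness that $(1,0)\in\Gamma$. For any $n$, the terms
\[
G_n(\cdots G_3(G_2(x_1,x_2),x_3)\cdots,x_n),\qquad G_j\in\{G,G'\},
\]
are pairwise compatible. Among them are $H^1,\dots,H^n$ such that $\xi(H^i)$ is the $i$-th projection.

\smallskip\emph{Step 4: Grafting.}
Let $s\in\Lk(a')$ be $k$-ary and let $i_1<\dots<i_k$ be in $[n]$. Define an $n$-ary operation $s[i_1,\dots,i_k]$ by
\[
s[i_1,\dots,i_k]_q(\bar x)=\begin{cases}s_q\bigl(H^{i_1}_q(\bar x),\dots,H^{i_k}_q(\bar x)\bigr)&\text{if $F'\subseteq q$ and $\bar x|_{F'}=(a',\dots,a')$,}\\ H^1_q(\bar x)&\text{otherwise.}\end{cases}
\]
In the first case, the arguments of $s_q$ restrict to $a'$ by idempotence. They agree on subsets that do not contain $F$, and by compatibility also on subsets that contain $F$ but not $v$. So they lie in one fibre of $\Lk(a')$, and the value is defined and lies in that fibre too. In particular, it agrees with $H^1_q(\bar x)$ on all subsets not containing $F'$. It follows that $s[i_1,\dots,i_k]\in\Lk(a)$.

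\smallskip\emph{Step 5: The contradiction.}
By Ramsey's theorem, for $n$ large there is a set $I\subseteq[n]$, as large as we wish, with the following property for each of the witnesses $s$ of $\Sigma$. For $i_1<\dots<i_k$ and $j$ in $I$, the $j$-th coefficient of $\xi(s[i_1,\dots,i_k])$ depends only on the position of $j$ relative to $i_1,\dots,i_k$. Call it $c_t$ if $j=i_t$. Call it $d_t$ if $j$ is none of the $i$'s and exactly $t$ of them precede $j$.

Divide $I$ into consecutive runs of $\kappa$ elements. Label the runs periodically by the elements of $D$, with every label used once per period. Choose $\bar x\in S^n$ such that $\theta(x_j)$ is the label of the run of $j$ for $j\in I$, and $\theta(x_j)=0$ for $j\notin I$. Each period defines a map $u\colon D\to S$ by $u(b)=H^i_p(\bar x)$, where $i$ is the first element of its run with label $b$. Note that $\theta(u(b))=b$. As $I$ is large, four periods define the same map $u$.

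Let $b_1,\dots,b_k\in D$; recall that $k\le4$. Let $i_t$ be the first element of the run with label $b_t$ in the $t$-th of these periods. In the linear form $\xi(s[i_1,\dots,i_k])$ evaluated at $\theta(\bar x)$, each run that contains no $i_t$ contributes a multiple of $\kappa$, which is $0$. Hence
\[
\theta\bigl(s_p(u(b_1),\dots,u(b_k))\bigr)=\theta\bigl(s[i_1,\dots,i_k]_p(\bar x)\bigr)=\sum_{t=1}^k\bigl(c_t+(\kappa-1)d_t\bigr)b_t .
\]
The left-hand side defines idempotent operations on $D$ that satisfy $\Sigma$. The right-hand side shows that they are linear. If $D$ has only projections, then every coefficient vector has exactly one non-zero entry. So all $d_t$ vanish and at most one $c_t$ does not, and our operations are projections. In both cases they belong to $\Clo(D)$, which contradicts the badness of $D$.
\end{proof}

\section{From links to polymorphisms}\label{sec:transfer}

\subsection{Frames}

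An \emph{$n$-frame} is a finite set $U\subseteq\Q$ with structures $U^1,\dots,U^n\in\K(U)$. A \emph{labelled} frame also carries finitely many unary predicates. An embedding of frames is an increasing map that is an embedding in each coordinate and for the labels. It is \emph{over $A$} if it fixes $A$ pointwise.

Closures and free amalgams of frames are formed coordinatewise, with new points placed in $\Q$ in any way consistent with the given orders. Every finite increasing partial map extends to an automorphism of $(\Q;<)$, and such automorphisms transport gauges. So we may freely replace frames by isomorphic copies.

\begin{lemma}\label{lem:ramsey}
Let $A\subseteq U$ be labelled $n$-frames and $c\in\mathbb N$. There is a labelled $n$-frame $U'\supseteq A$ with the following property. For every $c$-colouring of the sets $z\subseteq U'\setminus A$ with $|z|\le w$, there is a copy of $U$ over $A$ in which the colour of $z$ depends only on the isomorphism type of $A\cup z$ over $A$.
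\end{lemma}

\begin{proof}
Regard labelled $n$-frames as ordered structures with $n$ disjoint copies of $\tau^+$. Their class is hereditary and has strong amalgamation by Lemma~\ref{lem:amalgam}. Let $V$ satisfy the three conditions of Theorem~\ref{thm:HN}. By the first one, $<$ is acyclic on $V$ and linear on its irreducible substructures. In particular, subsets of irreducible substructures are irreducible.

Take the closure of $V$ in each coordinate and extend $<$ to a linear order. A rule application involves at most $w$ elements, and these have a completion in our class. Hence its head is not $\bot$. If the entries of the head lie in an irreducible substructure of $V$, then the map to that completion is an embedding on them, so the head already holds in $V$. We have thus completed $V$, and the class is Ramsey.

To fix $A$ we argue as in~\cite{BPT}. Consider a colouring in the Fra\"iss\'e limit of the class. For each copy $A'$ of $A$, choose an automorphism $\alpha_{A'}$ that maps $A'$ onto $A$. Give a copy $A'\cup z'$ of $A\cup z$ the colour of $\alpha_{A'}(z')$. Apply the Ramsey property successively for the finitely many $z\subseteq U\setminus A$, and move the resulting copy of $U$ by the automorphism chosen for its copy of $A$. Compactness then gives a finite $U'$.
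\end{proof}

A \emph{solution} $\varphi$ of an $n$-frame $U$ assigns a structure $\varphi_z\in B(z)$ to each face $z\subseteq U$. These structures must be compatible under restriction, and $\varphi_z$ must satisfy every $R^*(\bar u)$ that holds in all of $U^1|_z,\dots,U^n|_z$. If $\gamma$ is a gauge, then $(\gamma\varphi)_z=\gamma_z(\varphi_z)$ defines another solution.

A face $z$ is \emph{diagonal} if $U^1|_z=\dots=U^n|_z\in B(z)$. Subsets of diagonal faces are diagonal. A solution is \emph{correct} at a diagonal face $z$ if $\varphi_z=U^1|_z$. It is \emph{normal on} $A\subseteq U$ if it is correct at all diagonal faces contained in $A$.

\subsection{Fixing the gauge}

The next proposition will be used with $E=\emptyset$, where the assumption on $\varphi$ is void. The general form is needed for the induction.

\begin{proposition}\label{prop:gauge}
For every $n$-frame $A$ and every $E\subseteq A$, there is an $n$-frame $A^+\supseteq A$ with the following property. If a solution $\varphi$ of $A^+$ is correct at all diagonal faces that do not contain $E$, then $\gamma\varphi$ is normal on $A$ for some gauge $\gamma$ supported on $E$.
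\end{proposition}

\begin{proof}
We use downward induction on $|E|$, for all frames simultaneously. If $E$ is not a diagonal face, in particular if $|E|>w$, then no diagonal face contains $E$ and there is nothing to prove. So let $E$ be a diagonal face.

\smallskip\emph{Step 1: Moving away from $A$.}
We build a frame $W\supseteq A$ with layers $L_0,\dots,L_\ell$ over $E$, together with subframes $M_0,M_1,\dots$ that contain $E$. Start with $W=M_0=A$ and $L_0=A\setminus E$. As long as $M_j\not\subseteq E\cup L_\ell$, do the following.
\begin{itemize}
\item Choose a point $o_j\in M_j\setminus E$ whose layer $L_t$ is lowest.
\item Let $N_j\supseteq M_j$ be the frame given by the induction hypothesis for $M_j$ and $E\cup\{o_j\}$.
\item Amalgamate $N_j$ freely with the current $W$ over $M_j$, and put its new points into $L_{t+1}$.
\item Set $M_{j+1}=N_j\setminus\{o_j\}$.
\end{itemize}
By induction on $j$, we have $N_j\subseteq E\cup L_t\cup L_{t+1}$. Each step removes one point of the lowest layer from $M_j$ and adds points only in the next layer. So the process stops, with some $M_{j_*}\subseteq E\cup L_\ell$.

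Next consider a face $p$ with $p\cap A=E$ and a structure $y\in B(p)$ that extends $A^1|_E$. Up to increasing bijections over $A$, there are finitely many such pairs. For each of them, amalgamate freely over $E$ a copy of the frame $(p;y,\dots,y)$. Give it the same order type over $A$ as $p$, and put its new points into $L_\ell$. This completes $W$.

In each coordinate, $W$ is the closure of its short facts. By Lemmas~\ref{lem:layers} and~\ref{lem:amalgam}, for $z\subseteq L_\ell$ the isomorphism type of $A\cup z$ over $A$ is determined by the type of $E\cup z$ over $E$ and the order type of $z$ over $A$. Let $A^+$ be given by Lemma~\ref{lem:ramsey} for $A\subseteq W$, with $|B|$ colours.

\smallskip\emph{Step 2: Normalising the last layer.}
Let $\varphi$ be as in the statement. Colour $z\subseteq A^+\setminus A$ by $\varphi_{E\cup z}$ if $E\cup z$ is a face, and arbitrarily otherwise. Identify $W$ with the copy given by Lemma~\ref{lem:ramsey}. For a face $z$ with $E\subseteq z\subseteq E\cup L_\ell$, the value $\varphi_z$ now depends only on the type of $z$ over $E$ and its order type over $A$.

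We define a gauge $h$. Let $p\supseteq E$ be a face and let $y\in B(p)$ extend $A^1|_E$. Obtain $p'$ from $p$ by moving each point of $p\cap L_0$ slightly to the right, passing no point of $p\cup A$. Choose a diagonal face $z$ with $E\subseteq z\subseteq E\cup L_\ell$ that carries a copy of $y$ and has the same order type over $A$ as $p'$. Put $h_p(y)=\varphi_z$. This does not depend on the choice of $z$. For all other $p$ and $y$, put $h_p(y)=y$.

The maps $h_p$ commute with restrictions to sets containing $E$, by the independence of choices. They commute with the other restrictions because $\varphi$ is correct at diagonal faces not containing $E$. They preserve every $R^*(\bar u)$ because $\varphi$ is a solution. Hence $h$ is a gauge supported on $E$, and it is invertible by Lemma~\ref{lem:rigid}. The solution $h^{-1}\varphi$ is normal on $E\cup L_\ell$, and in particular on $M_{j_*}$.

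\smallskip\emph{Step 3: Returning to $A$.}
Suppose that $\gamma$ is supported on $E$ and that $\gamma\varphi$ is normal on $M_{j+1}=N_j\setminus\{o_j\}$. Within $N_j$, the solution $\gamma\varphi$ is correct at the diagonal faces that avoid $o_j$ and at those that do not contain $E$. These are all the diagonal faces that do not contain $E\cup\{o_j\}$. By the choice of $N_j$, there is a gauge $\gamma'$ supported on $E\cup\{o_j\}$ such that $\gamma'\gamma\varphi$ is normal on $M_j$. The gauge $\gamma'\gamma$ is supported on $E$. Descending from $j_*$ to $0$ proves the proposition.
\end{proof}

\subsection{The gauge does not matter}

For the rest of this section, assume that $\Pol(\fr T_\Phi)$ does not satisfy $\Sigma$. Fix $F,a,D,\xi$ as given by Lemma~\ref{lem:start} and Proposition~\ref{prop:link}. From now on, every frame contains $F$ and induces $a$ on it in each coordinate, and all embeddings, copies, and isomorphism types are over $F$.

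An $m$-frame $U$ is \emph{rich} if it contains a copy of every $m$-frame with at most $w$ points. Rich frames exist by free amalgamation. A solution $\psi$ of $U$ is \emph{canonical} if, for faces $z\supseteq F$, the value $\psi_z$ depends only on the isomorphism type of the subframe on $z$. We use the same word for a gauge $\delta$ if this holds for the maps $\delta_z$.

A normal canonical solution $\psi$ of a rich $m$-frame defines an $m$-ary operation $\bar\psi\in\Lk(a)$. For $x_1,\dots,x_m$ in one fibre at $p$, put
\[
\bar\psi_p(x_1,\dots,x_m)=\psi_z,\qquad\text{where $z$ is a copy of the frame $(p;x_1,\dots,x_m)$.}
\]
The face $F$ and the subsets of $z$ that do not contain $F$ are diagonal. By normality, the value therefore lies in the same fibre. Normality also gives idempotence, and (L1) and (L2) hold because $\psi$ is a canonical solution.

\begin{lemma}\label{lem:independent}
Let $\psi$ and $\psi'=\delta\psi$ be normal canonical solutions of a rich $m$-frame $U$, where the gauge $\delta$ is canonical on $U$. Then $\xi(\bar\psi')=\xi(\bar\psi)$.
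\end{lemma}

\begin{proof}
Let $p\supseteq F$ be a face and let $x_1,\dots,x_m\in\K(p)$ extend $a$. Write $\delta[x_1,\dots,x_m]$ for the map $\delta_z$, where $z$ is a copy of $(p;x_1,\dots,x_m)$ in $U$. For arguments in one fibre, put
\[
K_p(y,x_1,\dots,x_m)=\delta[x_1,\dots,x_m](y).
\]
Since $\psi$ and $\psi'$ are normal, $\delta$ fixes the structure on each diagonal face of $U$. So if all arguments of $K_p$ agree on a set $q\subseteq p$, then the value agrees with them on $q$. Thus $K$ is idempotent and preserves fibres. It satisfies (L1) and (L2) because $\delta$ is a canonical gauge. Hence $K\in\Lk(a)$.

The verification of (L2) used only the argument $y$. So the same reasoning shows that, for each $i$, the clone $\Lk(a)$ also contains
\[
K^i_p(y,x_1,\dots,x_i,x_i',x_i'',\dots,x_m)=\delta[x_1,\dots,x_i\cap x_i'\cap x_i'',\dots,x_m](y).
\]
Here $\cap$ intersects the sets of facts. This operation stays inside $\K(p)$, is idempotent, and commutes with restrictions.

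Let $r,r',r''$ be the coefficients of $x_i,x_i',x_i''$ in $\xi(K^i)$. They are equal, because $K^i$ is symmetric in these arguments. Substituting $(x,x,x')$ or $(x,x',x')$ for these arguments gives the same operation, so $r+r'=r$. Hence $r=r'=r''=0$. Identifying the three arguments turns $K^i$ into $K$, so the coefficient of $x_i$ in $\xi(K)$ is zero. Therefore $\xi(K)$ is the projection onto $y$. Since $\bar\psi'(\bar x)=K(\bar\psi(\bar x),\bar x)$, the lemma follows.
\end{proof}

\subsection{Reading a polymorphism}

Identify $a$ with a substructure of $\fr C$. Let $f\in\Pol(\fr A_\Phi)$ be $n$-ary, let $\pi\colon[n]\to[m]$, and let $U$ be an $m$-frame. A \emph{$\pi$-realisation} of $U$ is a tuple $e=(e_1,\dots,e_n)$ of embeddings $e_i\colon U^{\pi(i)}\to\fr C$ that fix $F$. No condition involves the order. By homogeneity, $\pi$-realisations exist and extend to larger frames.

Pull $\fr C$ back along $u\mapsto f(e_1(u),\dots,e_n(u))$, restrict the result to each face, and apply $\rho$. Since $f$ is a polymorphism, this gives a solution $f_e$ of $U$. A \emph{$\pi$-reading} of $f$ on $U$ is a normal canonical solution of the form $\gamma f_e$, where $\gamma$ is a gauge.

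\begin{lemma}\label{lem:exist}
For every $m$-frame $U$, there is an $m$-frame $U^\circ$ with the following property. For all $f$ and $\pi$, and every $\pi$-realisation $e$ of $U^\circ$, there are a gauge $\gamma$ and a copy of $U$ in $U^\circ$ on which $\gamma f_e$ is a $\pi$-reading.
\end{lemma}

\begin{proof}
Let $V$ be given by Lemma~\ref{lem:ramsey} for $F\subseteq U$. Let $U^\circ=V^+$ be given by Proposition~\ref{prop:gauge} with $E=\emptyset$. First make $f_e$ normal on $V$, and then choose a copy of $U$ on which the result is canonical.
\end{proof}

\begin{lemma}\label{lem:unique}
For every $m$, there is a rich $m$-frame $U_m$ such that, for all $f$ and $\pi$, the value $\xi(\bar\psi)$ is the same for all $\pi$-readings $\psi$ of $f$ on $U_m$.
\end{lemma}

\begin{proof}
\emph{Step 1: A chain of layers.}
By free amalgamation over $F$, there is an $m$-frame $W$, labelled by layers $L_0,\dots,L_\ell$ over $F$, with the following property. For every $j<\ell$, every $m$-frame $p$ with at most $w$ points, and every partition $p\setminus F=p_0\cup p_1$, there is a copy of $p$ with $p_0$ in $L_j$ and $p_1$ in $L_{j+1}$. In particular, every $F\cup L_j$ is rich.

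Let $W'$ be given by Lemma~\ref{lem:ramsey} for $F\subseteq W$. We use one colour for each triple consisting of an element of $B$ and two permutations of its sort. Discard the points outside $F$ that do not lie in exactly one layer, as they belong to no copy of $W$. Let $\widehat W$ be the coordinatewise closure of the short facts of $W'$. All its facts are facts of $W'$. So $\widehat W$ is a frame, and it has the same short facts as $W'$.

Let $U_m$ be a rich frame that contains copies of the two \emph{ends} of $\widehat W$, that is, of its subframes on $F\cup L_0$ and on $F\cup L_\ell$.

\smallskip\emph{Step 2: Joining two readings.}
Let $\psi=\gamma f_e$ and $\psi'=\gamma'f_{e'}$ be $\pi$-readings on $U_m$. Assume first that they are \emph{apart}: for each $i$, the images of $e_i$ and $e'_i$ meet only in $F$, and $\fr C$ induces their free amalgam on their union.

Transport $e,\gamma,\psi$ to the first end of $\widehat W$, and $e',\gamma',\psi'$ to the other end. By Lemmas~\ref{lem:amalgam} and~\ref{lem:layers}, $e$ and $e'$ together form a $\pi$-realisation of the subframe of $\widehat W$ on $F\cup L_0\cup L_\ell$. Extend it to a $\pi$-realisation $e''$ of the frame $\widehat W^+$ from Proposition~\ref{prop:gauge}, with $E=\emptyset$. We obtain a gauge $\gamma''$ such that $\chi=\gamma''f_{e''}$ is normal on $\widehat W$. Put $\delta=\gamma''\gamma^{-1}$ and $\delta'=\gamma''\gamma'^{-1}$. Then $\chi=\delta\psi$ on the first end and $\chi=\delta'\psi'$ on the other.

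Colour each face $z\supseteq F$ of $W'$ by $(\chi_z,\delta_z,\delta'_z)$. Pass to a copy of $W$ in $W'$ in which this colour depends only on the labelled isomorphism type. On any two consecutive layers together with $F$, this copy agrees with $\widehat W$. So $\chi$ is normal and canonical on each of its rich subframes $F\cup L_j$, where it defines an operation $\bar\chi_j\in\Lk(a)$. By Lemma~\ref{lem:independent},
\[
\xi(\bar\chi_0)=\xi(\bar\psi)\qquad\text{and}\qquad\xi(\bar\chi_\ell)=\xi(\bar\psi').
\]

\smallskip\emph{Step 3: Consecutive layers.}
Fix $j<\ell$. Cut each of the $|F|+1$ intervals of $\Q\setminus F$ at an irrational point. Let $Q_0$ be the union of the left parts and $Q_1$ the union of the right parts. For $x_1,\dots,x_m$ in one fibre at $p$, put $g_p(x_1,\dots,x_m)=\chi_z$. Here $z$ is a copy of $(p;x_1,\dots,x_m)$ in our copy of $W$, with $p\cap Q_0$ sent to $L_j$ and $p\cap Q_1$ sent to $L_{j+1}$. The value does not depend on $z$, and $g\in\Lk(a)$ for the same reasons as $\bar\psi$.

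For $t=0,1$, let $\iota_t\colon\Q\to F\cup Q_t$ be an increasing injection that fixes $F$. Then $g^{\iota_0}=\bar\chi_j$ and $g^{\iota_1}=\bar\chi_{j+1}$. Proposition~\ref{prop:link} gives $\xi(\bar\chi_j)=\xi(g)=\xi(\bar\chi_{j+1})$. Hence $\xi(\bar\psi)=\xi(\bar\psi')$.

\smallskip\emph{Step 4: Arbitrary readings.}
Now let $\psi$ and $\psi'$ be arbitrary. By Lemma~\ref{lem:amalgam} and homogeneity, $U_m^\circ$ has a $\pi$-realisation whose $i$-th image is freely amalgamated over $F$ with $e_i(U_m)\cup e_i'(U_m)$, for each $i$. Lemma~\ref{lem:exist} yields a third reading inside it. By Lemma~\ref{lem:amalgam}, this reading is apart from both $\psi$ and $\psi'$, so all three have the same value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
For an $n$-ary $f\in\Pol(\fr A_\Phi)$, put $\eta(f)=\xi(\bar\psi)$, where $\psi$ is any $\id$-reading of $f$ on $U_n$. This is well defined by Lemmas~\ref{lem:exist} and~\ref{lem:unique}. Fix one $\id$-realisation $e$ of $U_n^\circ$. Then $\eta(f)$ is determined by $f_e$, and hence by the values of $f$ on a finite set that depends only on $n$. So $\eta$ is uniformly continuous.

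Let $\pi\colon[n]\to[m]$. An $\id$-reading of $f^\pi$ through $(e_1,\dots,e_m)$ is a $\pi$-reading of $f$ through $(e_{\pi(1)},\dots,e_{\pi(n)})$. So $\eta(f^\pi)$ is the common value of the $\pi$-readings of $f$ on $U_m$.

Let $V$ be an $n$-frame that contains copies of $U_n$ and of $(U_m;U_m^{\pi(1)},\dots,U_m^{\pi(n)})$. Let $\psi$ be an $\id$-reading of $f$ on $V$. Restricting it to the first copy shows that $\eta(f)=\xi(\bar\psi)$. Its restriction to the second copy is a $\pi$-reading of $f$ on $U_m$, and it defines the operation $\bar\psi^{\,\pi}$. Therefore
\[
\eta(f^\pi)=\xi(\bar\psi^{\,\pi})=\xi(\bar\psi)^\pi=\eta(f)^\pi.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
The positive cases are Proposition~\ref{prop:upper}. If $\Pol(\fr T_\Phi)$ does not satisfy $\Sigma_1$, then Theorem~\ref{thm:transfer} gives a uniformly continuous minion homomorphism to the clone of projections. By Theorem~\ref{thm:BOP}, $\fr A_\Phi$ pp-constructs every finite structure. So $\fm(\Phi)$ is \NP-hard, and it is in \NP{} by its definition.

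If $\Pol(\fr T_\Phi)$ does not satisfy $\Sigma_2$, then we obtain a uniformly continuous minion homomorphism to $\Clo(D)$ for a $\Sigma_2$-bad $D$. Choose a $\Z_\kappa$-linear map $\lambda\colon\Lambda\to\Z_\kappa$ with $\lambda(1)=1$. Then $\sum r_ix_i\mapsto\sum\lambda(r_i)x_i$ is a minion homomorphism $\Clo(D)\to\Pol(\fr E_\kappa)$. Theorems~\ref{thm:BOP} and~\ref{thm:ABD} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:dichotomy} and~\ref{thm:meta}]
By Theorem~\ref{thm:BPR}, write $\Phi$ as a disjunction of connected sentences $\Phi_j$. Let $(\Phi_i)_{i\in J}$ contain one representative of each equivalence class of disjuncts that is maximal under containment. The disjunction of these sentences is equivalent to $\Phi$.

We isolate the disjuncts as in~\cite{BMM,BPR}. For $i\in J$, choose for each other $j\in J$ a model of $\Phi_i$ that violates $\Phi_j$. Let $I_i$ be the disjoint union of these models. Then for every $I$,
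\[
I\models\Phi_i\quad\Longleftrightarrow\quad I+I_i\models\Phi ,
\]
where $+$ denotes disjoint union. This is a polynomial-time reduction. It also preserves definability in $\Cinf$, because adding a fixed structure preserves equivalence in $k$-variable counting logic.

\smallskip\emph{The classification.}
If all $\Pol(\fr T_{\Phi_i})$ with $i\in J$ satisfy $\Sigma_1$, then $\fm(\Phi)\in\PP$. Otherwise $\fm(\Phi)$ is \NP-complete by Theorem~\ref{thm:connected} and the reduction above. This proves Theorem~\ref{thm:dichotomy}.

If they all satisfy $\Sigma_2$, then $\Phi$ is Datalog-rewritable, since Datalog is closed under intersections. Otherwise $\fm(\Phi)$ is not definable in $\Cinf$, and in particular $\Phi$ is not Datalog-rewritable. This proves Theorem~\ref{thm:meta}(3).

\smallskip\emph{The upper bounds.}
Use $\Sigma=\Sigma_2$ for Datalog-rewritability and $\Sigma=\Sigma_1$ for tractability. Guess a set $J'$ of disjuncts. For each disjunct $\Phi_j$, guess $i\in J'$ and verify $\fm(\Phi_j)\subseteq\fm(\Phi_i)$ by Theorem~\ref{thm:BPR}. For each $i\in J'$, compute $\fr T_{\Phi_i}$, guess tables of operations of arity at most four, and check that they are polymorphisms satisfying $\Sigma$. This takes non-deterministic 2-exponential time. Acceptance implies the property in question. Conversely, if the property holds, then the choice $J'=J$ succeeds; for tractability, this uses $\PP\neq\NP$.

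\smallskip\emph{The lower bounds.}
The lower bound for Datalog-rewritability is inherited from MMSNP~\cite{BL}. The following reduction gives both bounds. By~\cite{BL}, it is \TN-hard to decide whether $\fm(\Psi_1)\subseteq\fm(\Psi_2)$, where $\Psi_1$ is a negated conjunctive query and $\Psi_2$ is an MMSNP sentence. Relativising both to a fresh unary predicate turns them into GMSNP sentences and does not affect containment~\cite{BPR}. Let $\Psi_3$ express the 3-colourability of a fresh binary relation, and put
\[
\Phi=\Psi_1\wedge(\Psi_2\vee\Psi_3).
\]
After renaming variables apart and distributing, this is a GMSNP sentence of polynomial size.

If the containment holds, then $\Phi$ is equivalent to $\Psi_1$. So it is Datalog-rewritable and $\fm(\Phi)\in\PP$. Otherwise, fix a model $I_0$ of $\Psi_1\wedge\neg\Psi_2$ in which the fresh binary relation is empty. For a graph $G$ in that relation, $I_0+G\models\Phi$ if and only if $G$ is 3-colourable. So $\fm(\Phi)$ is \NP-complete. It is also not definable in $\Cinf$, since the triangle pp-constructs $\fr E_2$ and Theorem~\ref{thm:ABD} applies.
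\end{proof}

\section{Conclusion and outlook}

For a connected GMSNP sentence, tractability and Datalog-rewritability are decided by the polymorphisms of one finite structure of 2-exponential size. This gives the dichotomy for all of GMSNP and optimal bounds for the two associated decision problems.

The Bodirsky--Pinsker conjecture itself remains open. Beyond the Ramsey property, our proof uses three features of the class $\K$. It is closed under pullbacks, so we never have to track which points a polymorphism identifies. Its amalgams are local in the sense of Lemma~\ref{lem:layers}. Finally, it is closed under intersections, which is used only in Lemma~\ref{lem:independent}. A natural next case is that of arbitrary first-order reducts of homogeneous structures with free amalgamation, where the first and the last of these features may fail.

\end{document}
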